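\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}

\title[Renormalized area and Loewner energy]{Renormalized area and the Loewner energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary 53A10; Secondary 30C55, 30F60, 53C42.}
\keywords{Minimal surfaces, hyperbolic space, renormalized area, Loewner energy}

\begin{abstract}
We prove a sharp bound for the renormalized area of a minimal surface in hyperbolic three-space in terms of the Loewner energy of its smooth boundary curve. For area-minimizing surfaces we show that the reverse inequality holds up to a universal constant. This gives a quantitative answer to a question of Bishop.
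\end{abstract}

\maketitle

\section{Introduction}

This paper compares two M\"obius invariants of a Jordan curve: its Loewner energy, and the renormalized area of a minimal surface that it bounds in hyperbolic space. We use the model
\[
\HH=\{(z,r): z\in\mathbb C,\ r>0\},\qquad g_H=\frac{|dz|^2+dr^2}{r^2},
\]
whose sphere at infinity is $\hat{\mathbb C}$. Throughout, $\gamma\subset\hat{\mathbb C}$ is a $C^\infty$ Jordan curve with complementary components $\Omega_+$ and $\Omega_-$. A surface $Y\subset\HH$ \emph{spans} $\gamma$ if its closure is a smooth compact embedded surface with boundary $\gamma$, transverse to $\hat{\mathbb C}$. It is \emph{area-minimizing} if the regions it bounds minimize perimeter under compactly supported changes. Every $\gamma$ is spanned by such a surface \cite{An,HL,Lin,To}.

Let $Y$ be a minimal surface spanning a bounded curve $\gamma$ of length $L$. The \emph{renormalized area} $\cA(Y)$ is defined by
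\[
\operatorname{Area}(Y\cap\{r>\epsilon\})=L\epsilon^{-1}+\cA(Y)+o(1).
\]
A totally geodesic plane has $\cA=-2\pi$, so we work with the deficit $F(Y)=-2\pi-\cA(Y)$. By a formula of Alexakis--Mazzeo \cite{AM},
\begin{equation}\label{AM}
F(Y)=\frac12\int_Y|A|^2+2\pi\big(\chi(Y)-1\big),
\end{equation}
where $A$ is the second fundamental form. In particular $F$ is M\"obius invariant. It is also nonnegative \cite{Be}.

The \emph{Loewner energy} $I^L(\gamma)$ was defined by Rohde--Wang \cite{RW} through the Loewner equation. Wang \cite{W} identified it with a multiple of the universal Liouville action of Takhtajan--Teo \cite{TT}, the K\"ahler potential of the Weil--Petersson metric. She also proved that if $\infty\in\gamma$, and $f_\pm$ map the upper half-plane $\mathbb U$ conformally onto $\Omega_\pm$ fixing $\infty$, then
\begin{equation}\label{Wang}
\pi I^L(\gamma)=\int_{\mathbb U}\Big|\frac{f_+''}{f_+'}\Big|^2+\int_{\mathbb U}\Big|\frac{f_-''}{f_-'}\Big|^2 .
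\end{equation}

Bishop \cite{Bi} showed that a general Jordan curve has finite Loewner energy exactly when it bounds a minimal surface of finite topology and finite renormalized area, or equivalently of finite total curvature. (See \cite{DMSST} for related work in anti-de Sitter space.) In the questions accompanying that work he asked how the values of these quantities are related, and which surface should be used when there are several. His theorem concerns finiteness, and does not assert that the quantities are comparable. The closest quantitative result we know of is due to Bridgeman--Bromberg--Vargas Pallete--Wang \cite{BBVW}, who expressed $I^L$ as a renormalized \emph{volume}.

Our first result holds for every minimal surface.

\begin{theorem}\label{Thm1}
Let $Y\subset\HH$ be a minimal surface spanning $\gamma$. Then
\begin{equation}\label{sharp}
-2\pi-\cA(Y)\le\frac{\pi}{4}\,I^L(\gamma).
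\end{equation}
Equality holds if and only if $\gamma$ is a circle, and the constant $\pi/4$ cannot be lowered.
\end{theorem}

For the opposite inequality we use an area-minimizing surface.

\begin{theorem}\label{Thm2}
There is a universal constant $C$ such that every area-minimizing surface $Y$ spanning $\gamma$ satisfies \smallskip

\noindent $(i)$ $I^L(\gamma)\le C\big(-2\pi-\cA(Y)\big)$; \smallskip

\noindent $(ii)$ $\int_Y|A|^2\le C\big(-2\pi-\cA(Y)\big)$. \smallskip

\noindent Consequently $I^L(\gamma)$, $-2\pi-\cA(Y)$ and $\int_Y|A|^2$ are comparable, with universal constants.
\end{theorem}

\begin{remark}
No smallness is assumed, and $C$ depends neither on the genus of $Y$ nor on the quasiconformal distortion of $\gamma$. It comes from a compactness argument, and we do not know its best value. We treat only smooth curves, but no bound on their derivatives enters the inequalities.
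\end{remark}

The proof of Theorem \ref{Thm2} is built on an idea of Gursky--Nguyen--Tyrrell \cite{GNT}. To classify critical points of $\cA$, they used the eigenfunction $u=1/r$ of $Y$ and the function
\begin{equation}\label{eta}
\eta=u^2-|\nabla u|^2=\frac{1-|\bar\nabla r|^2}{r^2},
\end{equation}
where $\bar\nabla$ is the Euclidean gradient on $Y$. They observed that in two dimensions $\nabla\eta$ determines the norm of the trace-free Hessian of $u$ away from critical points, and that at a critical point the Hessian is definite when $|A|^2<2$. They then obtained this bound on $|A|$ by $\epsilon$-regularity.

We use these tools for a different purpose. If $\infty\in\gamma$, the integral of $\eta$ with respect to Euclidean area is $F(Y)$. The same expression, with $r$ replaced by the reciprocal of the Poincar\'e density of $\Omega_\pm$, integrates to $\pi I^L(\gamma)$. To compare the two integrals we move the pole of $u$ through $\Omega_\pm$ and record where on $Y$ the minimum of $u$ occurs. The error is controlled by the total curvature and by the area of the set of points that are never minima, and $\epsilon$-regularity bounds both.

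Theorem \ref{Thm1} comes from an exact relation between the two invariants. For $|h|<1$ let $e(h)$ be the least value of the renormalized functional $\operatorname{Area}-2h\operatorname{Vol}$ among surfaces asymptotic to $\gamma$, normalized to vanish for circles (Definition \ref{edef}).

\begin{theorem}\label{Thm3}
The function $e$ is concave on $(-1,1)$. If $Y$ is area-minimizing, then
\[
e(0)=2\pi+\cA(Y),\qquad \lim_{h\to1}\frac{e(h)+e(-h)}{2}=-\frac\pi4\,I^L(\gamma).
\]
\end{theorem}

The concavity argument is adapted from those of Bavard--Pansu \cite{BP} and Bray \cite{Br} for isoperimetric profiles, and the limit is identified using \cite{BBVW}. For convex cocompact manifolds, renormalized volume was related to minimal surfaces in \cite{CM} and to isoperimetric regions in \cite{VV}.

There is also a consequence in which no surfaces appear. If $G$ is the Grunsky operator of $\gamma$, then by \cite{TT,W}
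\begin{equation}\label{det}
I^L(\gamma)=-12\log\det(1-GG^*).
\end{equation}
Although $\|G\|$ can be arbitrarily close to $1$, this quantity is controlled by the Hilbert--Schmidt norm.

\begin{corollary}\label{Cor}
There is a universal $C$ such that $12\|G\|_{HS}^2\le I^L(\gamma)\le C\|G\|_{HS}^2$.
\end{corollary}

\subsection{Organization of the paper}
Section \ref{SecA} collects the identities for $u$ and the asymptotics we need. In Section \ref{SecH} we estimate $I^L$ in terms of the horoballs that touch a minimal surface. Theorem \ref{Thm2} is proved in Section \ref{SecER}, Theorems \ref{Thm3} and \ref{Thm1} in Section \ref{SecC}, and Corollary \ref{Cor} in Section \ref{SecG}.

\section{Asymptotics}\label{SecA}

Let $Y$ be a minimal surface spanning $\gamma$, with induced metric $g$. Since $\HH$ contains no closed minimal surface, $Y$ is connected. It divides $\HH$ into regions $W_\pm$ adjacent to $\Omega_\pm$. Let $N$ be the unit normal pointing into $W_+$, and let $A=\nabla N$ have eigenvalues $\pm\lambda$, $\lambda\geq0$. We write $|E|$ for the area of $E\subset Y$.

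Each choice of the point $\infty$ gives a half-space model. We fix one in which $\gamma$ is bounded, call its height function $\delta$, and put $Y_\epsilon=Y\cap\{\delta>\epsilon\}$. The curve $\partial Y_\epsilon$ has length $O(1/\epsilon)$ and bounded geodesic curvature, and $\int_Y\delta^a<\infty$ for $a>1$. A smooth tensor is said to be $O(\delta^a)$ if it and each of its covariant derivatives satisfy this bound. Constants in such bounds may depend on $Y$.

Near $\gamma$, the surface is the normal graph over the vertical cylinder on $\gamma$ of a smooth function
\begin{equation}\label{graph}
\tfrac12\kappa\,\delta^2+O(\delta^3),
\end{equation}
where $\kappa$ is the curvature of $\gamma$ (see \cite{AM}, or \cite[Section 2]{GNT}). Thus $\bar Y$ is umbilic along $\gamma$ in the Euclidean metric, and $A=O(\delta^2)$.

Now take any half-space model. Let $u=1/r$, let $\nu$ be the vertical component of the Euclidean unit normal in the direction of $N$, and put $p=\nu u$. On $\HH$ we have $\nabla^2u=ug_H$, and $du(N)=-p$. Hence on $Y$
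\begin{equation}\label{ids}
\nabla^2u=u(g+\nu A),\qquad |\nabla u|^2=u^2(1-\nu^2),\qquad \nabla p=-A\nabla u .
\end{equation}
In particular $\Delta u=2u$, and the function in \eqref{eta} is $\eta=p^2$. Since $A$ is trace-free and divergence-free, and $A^2=\lambda^2\,\mathrm{Id}$,
\begin{equation}\label{ids2}
\Delta\log u=1+\nu^2,\qquad \Delta p+|A|^2p=0,\qquad |\nabla p|^2=\lambda^2u^2(1-\nu^2).
\end{equation}

\begin{lemma}\label{tilt}
If $\infty\in\gamma$, then $\int_Y\nu^2=F(Y)$.
\end{lemma}

\begin{proof}
Let $\nu_0$ be the corresponding function in the bounded model. By \eqref{graph}, the flux of $-\nabla\log\delta$ through $\partial Y_\epsilon$ is $L/\epsilon+O(\epsilon)$. So \eqref{ids2} gives $\int_Y\nu_0^2=-\cA(Y)$.

Put the chosen point of $\gamma$ at the origin of the bounded model, and let $X$ be the position vector. Then $u$ is a multiple of $|X|^2/\delta$, so $\nu^2-\nu_0^2=\Delta\log|X|^2$. By conformal invariance we may integrate this in the Euclidean metric. Along $\gamma$ the conormal is vertical and $X$ is horizontal, so there is no boundary term. A small half-circle about the origin contributes $-2\pi+o(1)$.
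\end{proof}

All later renormalizations are made relative to the number
\[
\alpha_\epsilon=|Y_\epsilon|+F(Y).
\]

\begin{lemma}\label{GB}
Let $\Sigma$ be a Riemannian surface which, outside a compact set, is identified with the end of $Y$ and has metric $c^2g+O(\delta^{3/2})$ for a constant $c>0$. Let $\Sigma_\epsilon$ be the compact part bounded by $\partial Y_\epsilon$. Then
\[
-\int_{\Sigma_\epsilon}K_\Sigma=\alpha_\epsilon+2\pi\big(1-\chi(\Sigma)\big)+o(1).
\]
\end{lemma}

\begin{proof}
The total geodesic curvatures of $\partial\Sigma_\epsilon$ and $\partial Y_\epsilon$ differ by $O(\epsilon^{1/2})$. Apply the Gauss--Bonnet formula to both surfaces, and use $K_Y=-1-\lambda^2$ and \eqref{AM}.
\end{proof}

\section{An estimate for the Loewner energy}\label{SecH}

In this section $Y$ is any minimal surface spanning $\gamma$, and $\infty\in\gamma$. We describe the construction for $\Omega=\Omega_+$. For $\Omega_-$ one replaces $N$, $\nu$, $A$ by their negatives. Derivatives and integrals on $\Omega$ are Euclidean.

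Let $\rho=e^\phi$ be the density of the Poincar\'e metric of $\Omega$, so that $\Delta\phi=\rho^2$. The theorems of Koebe and Bieberbach give
\begin{equation}\label{Koebe}
\rho\ge\frac1{2\operatorname{dist}(\cdot,\gamma)},\qquad|\nabla\phi|\le2\rho .
\end{equation}
For $X=(z,r)$ let $P_X(\zeta)=2r/(r^2+|z-\zeta|^2)$. The set of $X$ with $P_X(\zeta)>1/R$ is the horoball of Euclidean radius $R$ based at $\zeta$. Following Epstein \cite{Ep}, we describe $Y$ by the horoballs that touch it. Put
\[
\rho_Y(\zeta)=e^{\phi_Y(\zeta)}=\max_{X\in Y}P_X(\zeta),\qquad w=\phi-\phi_Y .
\]
Since $P_X|d\zeta|$ is the visual metric from $X$, the function $w$ does not depend on the model.

For $X\in Y$ let $H(X)$ be the open horoball tangent to $Y$ at $X$ on the side of $N$, and let $\xi(X)$ be its base point. If $(N',\nu)$ is the Euclidean unit normal and $\nu<1$, the radius and base point are
\begin{equation}\label{xi}
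R=\frac r{1-\nu},\qquad \xi=z+RN'.
\end{equation}
The parallel surface at distance $t$ has metric $(\cosh t+A\sinh t)^2$ and height asymptotic to $2Re^{-t}$. Letting $t\to\infty$ gives
\begin{equation}\label{pull}
R^{-2}|d\xi|^2=g\big((1+A)\,\cdot\,,(1+A)\,\cdot\,\big).
\end{equation}

The \emph{contact set} is
\[
\cK=\cK_+=\{X\in Y: H(X)\cap Y=\emptyset\}.
\]
Every horoball based on $\gamma$ meets $Y$, so $\xi(\cK)\subset\Omega$. Conversely, if $X$ attains the maximum defining $\rho_Y(\zeta)$, then $X\in\cK$ and $\xi(X)=\zeta$. Given $X\in\cK$, pass to a model in which $\xi(X)=\infty$. There $X$ is a minimum point of $u$ and $\nu(X)=1$, so \eqref{ids} gives $g+A\ge0$. Hence
\begin{equation}\label{small}
\lambda\le1,\quad\text{that is, }|A|^2\le2,\quad\text{on }\cK .
\end{equation}

\begin{lemma}\label{horo}
$(i)$ $\phi_Y$ is locally Lipschitz, $|\nabla\phi_Y|\le4\rho$, and $\Delta\phi_Y\ge\rho_Y^2$ in the sense of distributions. \smallskip

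\noindent $(ii)$ For almost every $\zeta\in\Omega$ there is exactly one $X\in\cK$ with $\xi(X)=\zeta$. Under this correspondence $\rho_Y^2\,d\zeta=(1-\lambda^2)\,dA$ and
\begin{equation}\label{grad}
\frac{|\nabla\phi_Y|^2}{\rho_Y^2}=\frac{1+\nu}{1-\nu}.
\end{equation}

\noindent $(iii)$ A collar of $\gamma$ in $Y$ lies in $\cK$ and is mapped by $\xi$ diffeomorphically onto a collar of $\gamma$ in $\Omega$. There $w$ is smooth and $w=O(\delta^2)$. \smallskip

\noindent $(iv)$ $w\ge0$ and $|\nabla w|\le6\rho$.
\end{lemma}

\begin{proof}
$(i)$ We have $|\nabla\log P_X(\zeta)|\le2/|X-\zeta|$. Since $Y$ lies in the convex hull of $\gamma$, $|X-\zeta|\ge\operatorname{dist}(\zeta,\gamma)$ for $X\in Y$. With \eqref{Koebe} this gives the gradient bound.

Fix $\zeta_0=\xi(X)$ with $X\in\cK$. Near $X$, write $Y$ as the normal graph of a function $\psi$ over its tangent totally geodesic plane $\Pi$. By minimality $\psi$, $\nabla\psi$ and $\Delta\psi$ vanish at $X$. Let $e^{\phi_\Pi}$ be the Poincar\'e density of the round disk bounded by $\partial\Pi$ that contains $\zeta_0$. The orthogonal projection $x(\zeta)$ of this disk to $\Pi$ is an isometry. Using the point of $Y$ over $x(\zeta)$ in the definition of $\rho_Y$, we get
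\begin{equation}\label{support}
\phi_Y\ge\phi_\Pi+\psi\circ x\quad\text{near }\zeta_0,
\end{equation}
with equality at $\zeta_0$. The Laplacian of the right-hand side at $\zeta_0$ is $\rho_Y(\zeta_0)^2$. Thus $\Delta\phi_Y\ge\rho_Y^2$ in the barrier sense, and so in the sense of distributions.

$(ii)$ If $\phi_Y$ is differentiable at $\zeta=\xi(X)$, $X\in\cK$, then
\[
\rho_Y=1/R,\qquad \nabla\phi_Y=\nabla\log P_X=\rho_Y\,(z-\zeta)/r.
\]
These relations determine $X$, and with \eqref{xi} they give \eqref{grad}. The identity of measures follows from \eqref{pull}, \eqref{small} and the area formula.

$(iii)$ Work in the bounded model. By \eqref{xi}, $R$ and $\xi$ are smooth up to $\gamma$, and $\xi$ is a diffeomorphism of closed collars. As $\zeta\to\gamma$ we have $\rho_Y(\zeta)\to\infty$, while $P_X\le2/\delta(X)$. So the maximizing point lies in the collar, and must be $\xi^{-1}(\zeta)$.

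It follows that $1/\rho_Y$ is smooth up to $\gamma$. So is $1/\rho$, by the Kellogg--Warschawski theorem. The metric $v^{-2}|d\zeta|^2$ has curvature $v\Delta v-|\nabla v|^2$. Hence, by \eqref{pull} and $A=O(\delta^2)$, both functions satisfy
\[
v\Delta v-|\nabla v|^2=-1+O(d^2),\qquad d=\operatorname{dist}(\cdot,\gamma).
\]
This forces $v=d+\frac12(\Delta d)d^2+O(d^3)$ in both cases, so $w=O(\delta^2)$.

$(iv)$ If $w$ were somewhere negative, then by $(iii)$ it would have a negative minimum. At that point \eqref{support} gives $\rho^2-\rho_Y^2\ge0$, a contradiction. The gradient bound follows from $(i)$ and \eqref{Koebe}.
\end{proof}

Let $\Omega_\epsilon\Subset\Omega$ be the disk bounded by $\xi(\partial Y_\epsilon)$. By \eqref{pull} and Lemma \ref{horo}$(iii)$, Lemma \ref{GB} applies to the Poincar\'e metric and gives
\begin{equation}\label{areaP}
\int_{\Omega_\epsilon}\rho^2=\alpha_\epsilon+o(1).
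\end{equation}
On the other hand $\int_{\Omega_\epsilon}\rho_Y^2=\int_{\cK\cap Y_\epsilon}(1-\lambda^2)$. Subtracting, we obtain
\begin{equation}\label{mass}
m_\pm:=\int_{\Omega_\pm}(\rho^2-\rho_Y^2)=F(Y)+|Y\setminus\cK_\pm|+\int_{\cK_\pm}\lambda^2 .
\end{equation}

The next lemma is the counterpart of Lemma \ref{tilt} for the Loewner energy. The integrand is \eqref{eta} with $r$ replaced by $v=1/\rho$.

\begin{lemma}\label{PV}
Let $\tilde v>0$ be a measurable function on $\Omega$ such that $\log(\tilde v/v)$ is bounded and tends to $0$ at each finite point of $\gamma$. Then, with $f=f_+$,
\[
\lim_{\epsilon\to0}\int_{\{\tilde v>\epsilon\}}\frac{1-|\nabla v|^2}{v^2}=\int_{\mathbb U}\Big|\frac{f''}{f'}\Big|^2 .
\]
\end{lemma}

\begin{proof}
Let $x+iy$ be the coordinate on $\mathbb U$, and let $\sigma=\log|f'|$. Since $\gamma$ is smooth at $\infty$, $\sigma$ is bounded and $|\nabla\sigma|=|f''/f'|=O((1+|x|+y)^{-3})$. We have $v\circ f=ye^\sigma$, so the integrand pulls back to
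\[
\big(-2\sigma_y/y-|\nabla\sigma|^2\big)\,dx\,dy .
\]
As $\sigma$ is harmonic, $\int_{\mathbb R}\sigma_y\,dx=0$ for every $y$. Hence $\int_{\{y>\epsilon\}}\sigma_y/y=0$. Write $\tilde v\circ f=ye^{\sigma+\beta}$ and substitute $y=\epsilon e^{-t}$. By dominated convergence and Green's formula,
\begin{align*}
\int_{\{\tilde v\circ f>\epsilon\}}\frac{\sigma_y}y&=\iint\sigma_y(x,\epsilon e^{-t})\big(\mathbf 1_{t<\sigma+\beta}-\mathbf 1_{t<0}\big)\,dt\,dx\\
&\longrightarrow\int_{\mathbb R}(\sigma\sigma_y)(x,0)\,dx=-\int_{\mathbb U}|\nabla\sigma|^2 .
\end{align*}
The limit in the statement is therefore $2\int|\nabla\sigma|^2-\int|\nabla\sigma|^2$.
\end{proof}

\begin{proposition}\label{key}
For every minimal surface spanning $\gamma$, $\ \pi I^L(\gamma)\le67\,(m_++m_-)$.
\end{proposition}

\begin{proof}
On each of $\Omega_\pm$ we write
\begin{equation}\label{split}
\frac{1-|\nabla v|^2}{v^2}=\big(\rho_Y^2-|\nabla\phi_Y|^2\big)+\Big[(\rho^2-\rho_Y^2)+|\nabla w|^2-2\nabla\phi\cdot\nabla w\Big].
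\end{equation}
Since $w=O(\delta^2)$, the bracket is absolutely integrable. For the same reason the integrations by parts below have no boundary terms, as $\partial\Omega_\epsilon$ has Poincar\'e length $O(1/\epsilon)$. Writing $m$ for $m_\pm$, the integral of the bracket is
\[
m+\int|\nabla w|^2+2\int w\rho^2.
\]

We have $m=\int(1-e^{-2w})\rho^2$ and $1-e^{-2w}\ge\frac45\min(w,1)$. Therefore
\[
\int_{\{w\ge1\}}\rho^2\le\int\min(w,1)\rho^2\le\tfrac54m,\qquad\int_{\{w\ge1\}}|\nabla w|^2\le45m .
\]
The linear isoperimetric inequality of the hyperbolic plane gives
\[
\int(w-1)_+\,\rho^2\le\int|\nabla(w-1)_+|\,\rho\le\tfrac{15}2m,
\]
so $\int w\rho^2\le9m$. Testing $\Delta w\le\rho^2-\rho_Y^2$ against $(1-w)_+$ gives $\int_{\{w<1\}}|\nabla w|^2\le m$. The bracket thus contributes at most $65m$.

For the first term in \eqref{split}, let $\tilde v(\zeta)$ be the height $r$ of the contact point. Then $\tilde v/v=(1-\nu)e^w$. This satisfies the hypothesis of Lemma \ref{PV}, because $w$ is bounded and \eqref{grad} and Lemma \ref{horo}$(i)$ keep $\nu$ away from $1$ on $\cK$. By Lemma \ref{horo}$(ii)$ and \eqref{small},
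\begin{align*}
\int_{\Omega_+\cap\{\tilde v>\epsilon\}}\big(\rho_Y^2-|\nabla\phi_Y|^2\big)&=\int_{\cK_+\cap\{r>\epsilon\}}\frac{-2\nu}{1-\nu}\,(1-\lambda^2)\\
&\le-\int_{\cK_+\cap\{r>\epsilon\}}2\nu(1-\lambda^2),
\end{align*}
and these integrals converge absolutely. For $\Omega_-$ we get the same bound over $\cK_-$ with the opposite sign. The contributions of $\cK_+\cap\cK_-$ cancel, so by \eqref{mass} the sum is at most
\[
2|Y\setminus\cK_+|+2|Y\setminus\cK_-|\le2(m_++m_-).
\]
Now let $\epsilon\to0$, and use Lemma \ref{PV} and \eqref{Wang}.
\end{proof}

\section{$\epsilon$-regularity}\label{SecER}

In this section $Y$ is area-minimizing, $\infty\in\gamma$, and $C$ denotes a universal constant. We write $B_a(X)$ for a ball in $\HH$. We use two standard properties of area-minimizing boundaries in three dimensions (see \cite{Ma}). \smallskip

\noindent $(a)$ $|Y\cap B_a(X)|\le|\partial B_a(X)|$. \smallskip

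\noindent $(b)$ A sequence of such boundaries through a fixed point has a subsequence converging to another one, smoothly on compact sets and with multiplicity one. In particular, $A$ and its derivatives are universally bounded. \smallskip

Define
\[
E_a(X)=\int_{Y\cap B_a(X)}\nu^2 .
\]
By $(a)$, Fubini's theorem and Lemma \ref{tilt},
\begin{equation}\label{Fub}
\int_YE_a\le|\partial B_a|\,F(Y).
\end{equation}

\begin{lemma}\label{point}
At every point of $Y$ we have $\nu^2+\lambda^2\le CE_1$. Hence $\int_Y\lambda^2\le CF(Y)$.
\end{lemma}

\begin{proof}
After a dilation, $r(X)=1$. By $(b)$, interior estimates apply to $\Delta p+|A|^2p=0$ and give $p^2+|\nabla p|^2\le CE_1$ at $X$. By \eqref{ids2} the left-hand side is $\nu^2+\lambda^2(1-\nu^2)$. Since $\lambda^2\nu^2\le C\nu^2$, the first claim follows. The second follows from \eqref{Fub}.
\end{proof}

\begin{lemma}\label{flat}
There are universal $a_0,\epsilon_0>0$ such that if $X\in Y$ and $E_{a_0}(X)\le\epsilon_0$, then $Y'=Y\cap B_{10}(X)$ has the following properties: \smallskip

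\noindent $(i)$ $|\nu|\le\frac12$ and $\lambda\le\frac12$ on $Y'$; \smallskip

\noindent $(ii)$ $\xi$ is injective on $Y'$; \smallskip

\noindent $(iii)$ $Y'$ does not meet $H(X)$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $Y_j$ with $E_j(X)\le1/j$, where we may take $X=(0,1)$. By $(b)$, a subsequence converges to an area-minimizing boundary $Y_\infty$ on which $\nu\equiv0$. By \eqref{ids2} $\lambda\equiv0$, so $Y_\infty$ is a union of parallel vertical planes. There is only one plane, since otherwise the dilates $tY_\infty$ would converge with multiplicity at least two as $t\to0$, contrary to $(b)$.

For a vertical plane, $\nu=\lambda=0$, the map $\xi$ is a diffeomorphism onto a half-plane, and $\partial H(X)$ touches the plane only at $X$, where the contact is nondegenerate. Hence $(i)$--$(iii)$ hold for $Y_j$ when $j$ is large, a contradiction.
\end{proof}

Call $X$ \emph{flat} if $E_{a_0}(X)\le\epsilon_0$. A flat point need not be a contact point, because $H(X)$ may meet a distant part of $Y$. The next proof shows that this can only happen near the base of $H(X)$, where $Y$ must be far from vertical. The area affected by one such piece of $Y$ decays geometrically from scale to scale.

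\begin{proposition}\label{shadow}
$|Y\setminus\cK_\pm|\le CF(Y)$.
\end{proposition}

\begin{proof}
It suffices to treat $\cK=\cK_+$. By \eqref{Fub}, the points that are not flat have area at most $CF(Y)$.

Let $X=(z,r)$ be flat and not in $\cK$. The horoball $H(X)$ is an increasing union of balls tangent to $Y$ at $X$. Let $B$ be the largest of these whose interior misses $Y$. By Lemma \ref{flat}$(iii)$, $\partial B$ is tangent to $Y$ at a point $X'=(z',r')$ at distance at least $10$ from $X$. The Euclidean radius of $H(X)$ satisfies $\frac23r\le R\le2r$, so
\[
\cosh10\le1+\frac{|X-X'|^2}{2rr'}\le1+\frac{8r}{r'} .
\]
Thus $r'\le r/100$, and the Euclidean radius $b$ of $B$ is at least $r/4$. The Euclidean center of $B$ has height greater than $b$, and $X'$ lies in the closure of $H(X)$. Therefore
\begin{equation}\label{cast}
|\nu(X')|\ge1-\frac{r'}b\ge\frac12,\qquad|\xi(X)-z'|^2\le2Rr'\le4rr' .
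\end{equation}

Choose a maximal family of points $X_j=(z_j,r_j)$ in $Y\cap\{|\nu|\ge\frac12\}$ with mutual distances at least $2$. By Lemmas \ref{point} and \ref{tilt} there are at most $CF(Y)$ of them. The point $X'$ lies within distance $2$ of some $X_j$, so that $e^{-2}\le r'/r_j\le e^2$ and $|z'-z_j|\le4r_j$. By \eqref{cast},
\begin{equation}\label{cast2}
r_j\le r,\qquad|\xi(X)-z_j|\le10\sqrt{rr_j}.
\end{equation}

For $k\ge0$ let $Y_{jk}$ be the set of flat points that satisfy \eqref{cast2} and $2^kr_j\le r<2^{k+1}r_j$. On this set $|z-z_j|\le12r$, so its diameter in $\HH$ is less than $10$. By Lemma \ref{flat}, $\xi$ is injective on $Y_{jk}$, and by \eqref{pull} its Jacobian is $(1-\lambda^2)R^2\ge r^2/3$. The image lies in a disk of area $100\pi\,2^{k+1}r_j^2$. Hence $|Y_{jk}|\le600\pi\,2^{-k}$. Summing over $k$ and $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
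Part $(ii)$ is contained in Lemma \ref{point}. Together with \eqref{mass} and Proposition \ref{shadow}, it gives $m_\pm\le CF(Y)$. Part $(i)$ then follows from Proposition \ref{key}. The last assertion follows from Theorem \ref{Thm1}, proved independently below, and from $F(Y)\le\frac12\int|A|^2$, which holds by \eqref{AM}.
\end{proof}

\section{Concavity}\label{SecC}

Fix an area-minimizing surface $Y$ spanning $\gamma$, and let $d_Y$ be the signed distance to $Y$, positive in $W_+$. For small $\epsilon$ the collar $Y\setminus Y_\epsilon$ lies in $\cK_+\cap\cK_-$. The normal geodesics through it therefore minimize distance to $Y$ for all time. Their union $\cT_\epsilon$ contains all points of $\HH$ sufficiently near $\gamma$. It carries coordinates $(x,t)\in(Y\setminus Y_\epsilon)\times\mathbb R$, with $t=d_Y$, in which
\begin{equation}\label{Fermi}
g_H=dt^2+\cosh^2t\,\big(g+O(\delta^2)\big).
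\end{equation}
Let $\cO_\epsilon=\HH\setminus\cT_\epsilon$.

\begin{definition}\label{edef}
Let $h=\tanh\tau$. The class $\cU_\tau$ consists of the smoothly bounded open sets $U\subset\HH$ such that, for some $\epsilon$, $U$ differs from $W_-$ in $\cO_\epsilon$ by a bounded set, and
\[
U\cap\cT_\epsilon=\{t<\tau+\psi(x)\},\qquad\psi=O(\delta^{3/2}).
\]
For such $U$ define
\begin{align*}
a(U)&=\lim_{\epsilon\to0}\Big(|\partial U\cap\cO_\epsilon|-\alpha_\epsilon\cosh^2\tau\Big),\\
V(U)&=\lim_{\epsilon\to0}\Big(\int_{\cO_\epsilon}(\mathbf 1_U-\mathbf 1_{W_-})-\alpha_\epsilon\int_0^\tau\cosh^2t\,dt\Big),
\end{align*}
and put $e(h)=\inf\{a(U)-2hV(U):U\in\cU_\tau\}$.
\end{definition}

The limits exist by \eqref{Fermi}, since $\int_Y\delta^{3/2}<\infty$. They do not change if the cutoff is displaced by $O(\epsilon^{3/2})$, since $\partial Y_\epsilon$ has length $O(1/\epsilon)$. In this section mean curvature means the average of the principal curvatures.

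Minimizers of $\operatorname{Area}-2h\operatorname{Vol}$ were constructed by Tonegawa \cite{To}. We include the argument because we need estimates that are uniform in $h$.

\begin{lemma}\label{exist}
The infimum $e(h)$ is attained, and every minimizer has connected boundary of constant mean curvature $h$. The function $e$ is continuous, and $e(0)=-F(Y)$.
\end{lemma}

\begin{proof}
For a round disk $D\subset\hat{\mathbb C}$ let $d_D$ be the signed distance to the plane spanning $\partial D$, positive toward $D$. Put
\[
Z_+=\bigcup_{D\subset\Omega_+}\{d_D>\tau\},\qquad Z_-=\bigcup_{D\subset\Omega_-}\{d_D>-\tau\}.
\]
Call $U$ an \emph{$h$-minimizer} if it contains $Z_-$, misses $Z_+$, and minimizes $\operatorname{Area}-2h\operatorname{Vol}$ under compactly supported changes.

Such sets exist. Since $Y$ lies in the convex hull of $\gamma$, the set $\{d_Y<\tau\}$ contains $Z_-$ and misses $Z_+$. Minimize among sets that agree with it outside a large ball. As $\Delta d_D=2\tanh d_D$, the divergence theorem shows that removing a nonempty intersection with $\{d_D>\tau\}$, $D\subset\Omega_+$, would lower the functional. So the minimizer misses $Z_+$, and likewise it contains $Z_-$. Now let the ball exhaust $\HH$.

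Next we show that every $h$-minimizer $U$ lies in $\cU_\tau$. Its boundary is smooth with mean curvature $h$. The condition in $\cO_\epsilon$ holds because $Z_\pm$ contains a neighborhood of each point of $\Omega_\pm$. Disks of a fixed radius tangent to $\gamma$ on either side span planes that are within $O(\delta)$ of $Y$ in $C^1$ above the point of tangency. Hence $|t-\tau|\le C\delta(x)$ on $\partial U\cap\cT_\epsilon$. By De Giorgi's theorem and Schauder estimates, $\partial U$ is a graph $t=\tau+\psi$ near infinity, with $\psi=O(\delta)$. By \eqref{Fermi}, the mean curvature equation takes the form
\[
\Delta\psi-2\psi=O(\delta^2).
\]
Formula \eqref{ids} in the bounded model gives $(\Delta-2)\delta^{3/2}\le-\frac54\delta^{3/2}$. The maximum principle and Schauder estimates now yield $\psi=O(\delta^{3/2})$. These bounds are uniform for $\tau$ in compact sets.

Given $U'\in\cU_\tau$, compare $U$ with $(U'\cap\cO_\epsilon)\cup(U\cap\cT_\epsilon)$. The area added along $\partial\cT_\epsilon$ is $O(\epsilon^{1/2})$, so every $h$-minimizer attains $e(h)$. In particular $e(0)=a(W_-)=-F(Y)$. If $h_j\to h$, a sequence of $h_j$-minimizers subconverges smoothly on compact sets to an $h$-minimizer. The uniform bound on $\psi$ then gives $e(h_j)\to e(h)$.

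Finally, the boundary of a minimizer has one end, and $\HH$ contains no closed surface of constant mean curvature $|h|<1$. So the boundary is connected.
\end{proof}

Let $U\in\cU_\tau$ have connected boundary $\Sigma$ with principal curvatures $h\pm\mu$. Then $K_\Sigma=-(1-h^2)-\mu^2$, and Lemma \ref{GB} gives
\begin{equation}\label{GBh}
(1-h^2)\,a(U)+\int_\Sigma\mu^2=2\pi\big(1-\chi(\Sigma)\big)\ge0 .
\end{equation}

\begin{proposition}\label{concave}
The function $e$ is concave. It is affine only if $Y$ is totally geodesic.
\end{proposition}

\begin{proof}
Let $U$ attain $e(h)$, and let $\Sigma=\partial U$. For $\theta$ near $\tau$, the parallel surface to $\Sigma$ at signed distance $\theta-\tau$ bounds a set $U_\theta\in\cU_\theta$. Its area element, relative to that of $\Sigma$, is
\[
\frac{\cosh^2\theta}{\cosh^2\tau}-\mu^2\sinh^2(\theta-\tau).
\]
Near infinity the normal geodesics of $\Sigma$ are within $O(\delta^{3/2})$ of the $t$-lines. Writing $a(\theta)=a(U_\theta)$ and $V(\theta)=V(U_\theta)$, we obtain
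\[
a(\theta)=(1-h^2)\,a(U)\cosh^2\theta-\sinh^2(\theta-\tau)\int_\Sigma\mu^2,\qquad V'(\theta)=a(\theta).
\]
By \eqref{GBh}, $a''-4a=-4\pi(1-\chi(\Sigma))\le0$. Define $b$ near $h$ by
\[
b(\tanh\theta)=a(\theta)-2V(\theta)\tanh\theta .
\]
Differentiating twice and using $V'=a$, we find
\[
b''(\tanh\theta)=(a''-4a)\cosh^4\theta\le0 .
\]
Also $e\le b$, with equality at $h$. Thus at every point the continuous function $e$ is locally touched from above by a concave function, and so $e$ is concave.

Suppose $e$ is affine, and take $h=0$, $U=W_-$. Then $b-e$ is concave and nonnegative and vanishes at $0$, so it vanishes near $0$. Hence the parallel surfaces of $Y$ are minimizers, and have mean curvature $\tanh\theta$. Their mean curvature is
\[
\frac{(1-\lambda^2)\tanh\theta}{1-\lambda^2\tanh^2\theta},
\]
so $\lambda\equiv0$.
\end{proof}

\subsection{The limit $h\to1$}

We recall Epstein's construction \cite{Ep}; see also \cite{BBVW}. Let $S_t$ be the envelope of the horospheres $\{X:P_X(\zeta)=e^t\rho(\zeta)\}$, $\zeta\in\Omega_+$. It is parametrized by $\zeta$, and the point $S_t(\zeta)$ depends only on $t$ and the $1$-jet of $\rho$ at $\zeta$. The curve $t\mapsto S_t(\zeta)$ is a unit speed geodesic ending at $\zeta$ and normal to each $S_t$. The signed area element of $S_t$ is $J\rho^2\,d\zeta$, where
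\begin{equation}\label{J}
J=\cosh^2t-s^2e^{-2t}.
\end{equation}
Here $s=\frac14(1-|z|^2)^2|\mathcal Sf(z)|$ at $\zeta=f(z)$, where $f$ maps the unit disk (or its exterior) conformally onto $\Omega_+$ and $\mathcal S$ is the Schwarzian derivative. For large $t_0$ the surface $S_{t_0}$ is properly embedded, and $(\zeta,t)$, $t>t_0$, are coordinates on the region between $S_{t_0}$ and $\Omega_+$.

Near $\gamma$, the same construction applied to $\rho_Y$ gives the coordinates in \eqref{Fermi}. By Lemma \ref{horo}$(iii)$ the two coordinate systems differ by $O(\delta^2)$ for bounded $t$, and $s=O(\delta^2)$. Put $Q_+=\int_{\Omega_+}s^2\rho^2$. Let $V_+$ be the signed volume between $Y$ and $S_0$, counted positively in $W_+$. Both are finite. Define $Q_-$ and $V_-$ in the same way from $\Omega_-$.

Then $V_++V_-$ is the signed volume between the two surfaces $S_0$. The main theorem of \cite{BBVW}, valid for curves of class $C^{5,\alpha}$, states that
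\begin{equation}\label{BBVW}
V_++V_--\tfrac12(Q_++Q_-)=\frac\pi4\,I^L(\gamma).
\end{equation}

\begin{proposition}\label{limit}
$e(h)\to Q_\pm-2V_\pm$ as $h\to\pm1$.
\end{proposition}

\begin{proof}
By symmetry it suffices to let $h=\tanh\tau\to1$. Put
\[
j(\zeta,t)=J-2h\int_0^tJ=j_0(t)+hs^2-(1+h)s^2e^{-2t},
\]
where $j_0(t)=\cosh^2t-2h\int_0^t\cosh^2$. Since $j_0'=2(\tanh t-h)\cosh^2t$, the function $j_0$ is least at $t=\tau$. We cut off along the geodesics that end on $\partial\Omega_\epsilon$, and use \eqref{areaP}. For large $\tau$ the surface $S_\tau$ bounds a set in $\cU_\tau$, so
\begin{equation}\label{up}
e(h)\le-2hV_++\int_{\Omega_+}\big(j(\zeta,\tau)-j_0(\tau)\big)\rho^2\le h\,(Q_+-2V_+).
\end{equation}

For the lower bound, let $U$ be an $h$-minimizer. There is a constant $c$, independent of $h$, such that each $X\in Y$ has $d_D(X)\ge-c$ for some disk $D\subset\Omega_-$. Hence $\{|d_Y|<\tau-c\}\subset Z_-\subset U$. Since $\partial U$ is connected and its end lies in $W_+$, we have $d_Y\ge\tau-c$ on $\partial U$. The surface $S_{t_0}$ lies within bounded distance of $Y$. So for large $\tau$ the coordinates $(\zeta,t)$ cover $\partial U$, and there $t\ge\tau-c'$ with $c'$ independent of $h$.

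Let $t^*(\zeta)$ be the last time at which the geodesic ending at $\zeta$ meets $\partial U$. Projection along these geodesics shows that the area of $\partial U$ over $\Omega_\epsilon$ is at least $\int_{\Omega_\epsilon}J(\zeta,t^*)\rho^2$. Also, $U$ contains no point with $t>t^*(\zeta)$. Since $h>0$,
\begin{align*}
e(h)&\ge-2hV_++\int_{\Omega_+}\big(j(\zeta,t^*)-j_0(\tau)\big)\rho^2\\
&\ge h\,(Q_+-2V_+)-2e^{-2(\tau-c')}Q_+ .
\end{align*}
Together with \eqref{up}, this proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
Combine Lemma \ref{exist}, Propositions \ref{concave} and \ref{limit}, and \eqref{BBVW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Let $Y'$ be any minimal surface spanning $\gamma$, and keep the area-minimizing surface $Y$ as the reference. By \eqref{graph}, $Y'$ bounds a set $U'\in\cU_0$. By \eqref{GBh} and \eqref{AM}, $a(U')=-F(Y')$. Theorem \ref{Thm3} gives
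\[
-F(Y')\ge e(0)\ge\lim_{h\to1}\frac{e(h)+e(-h)}2=-\frac\pi4I^L(\gamma),
\]
which is \eqref{sharp}. If equality holds then $e$ is affine, so $\gamma$ is a circle by Proposition \ref{concave}. For a circle both sides vanish.

To see that $\pi/4$ is optimal, let $\Omega_+$ be the image of $\{|z|>1\}$ under $f(z)=z+c/z$, with $c>0$ small. Then $\mathcal Sf=-6c/(z^2-c)^2$, so $\sup s=O(c)$ and
\[
Q_+=9c^2\int_{|z|>1}\frac{(|z|^2-1)^2}{|z|^8}+O(c^3)=3\pi c^2+O(c^3).
\]
The surface $S_0$ is complete with principal curvatures $O(c)$, so it is embedded and bounds a set in $\cU_0$. By \eqref{J} and \eqref{areaP} this set has $a=-Q_+$. Thus $F(Y)\ge Q_+$. The Grunsky operator of $f$ is diagonal with singular values $c^n$, $n\ge1$, so \eqref{det} gives $I^L=12c^2+O(c^4)$. Hence $F(Y)/I^L(\gamma)\to\pi/4$ as $c\to0$.
\end{proof}

\section{The Grunsky operator}\label{SecG}

The last argument is a calibration form of Crofton's formula; compare \cite{So}.

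\begin{proof}[Proof of Corollary \ref{Cor}]
The first inequality follows from \eqref{det}. By Theorem \ref{Thm2}, the second follows once we show that $F(Y)\le4\pi\|G\|_{HS}^2$. Work in the bounded model with $\Omega_+$ bounded, and put
\[
q(\zeta)=\frac4\pi\int_{\Omega_-}\frac{d\zeta'}{|\zeta-\zeta'|^4},\qquad\zeta\in\Omega_+ .
\]
The identity of Bergman--Schiffer \cite{BS} (see also \cite{TT}) reads
\begin{equation}\label{BS}
4\pi\|G\|_{HS}^2=\int_{\Omega_+}(\rho^2-q).
\end{equation}

Let $\omega_E(X)=\frac1{4\pi}\int_EP_X^2$ be the hyperbolic harmonic measure of $E\subset\hat{\mathbb C}$. The vector field $T=2\nabla\omega_{\Omega_+}$ is divergence-free. Moreover $|T|\le1$, since $|\nabla\omega_E|$ is largest when $E$ is a visual hemisphere. The flux density of $T$ through $\Omega_+$ at infinity is $q$.

We claim that the flux of $T$ through $W_+\cap\partial\cT_\epsilon$ tends to zero. For $x\in\partial Y_\epsilon$, let $D$ be the disk on the side of $N$ bounded by the totally geodesic plane tangent to $Y$ at $x$. Along the normal geodesic through $x$, the field $\nabla\omega_D$ is tangent to that geodesic. Since $|\nabla\log P_X|=1$ as a function of $X$,
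\[
|T-2\nabla\omega_D|\le4\,\omega_{\Omega_+\triangle D}.
\]
By \eqref{graph}, $\partial D$ is within $C(\epsilon+|\ell|)^3$ of $\gamma$ near $x$, where $\ell$ is arclength on $\gamma$ measured from the point nearest $x$. The point $(x,t)$, $t\ge0$, has height $O(\epsilon e^{-t})$. Hence at this point
\[
\omega_{\Omega_+\triangle D}\le C\epsilon^2e^{-2t}\Big(1+\int_\gamma\frac{d\ell}{\epsilon+|\ell|}\Big)\le C\epsilon^2|\log\epsilon|\,e^{-2t}.
\]
By \eqref{Fermi} the flux is $O(\epsilon|\log\epsilon|)$, which proves the claim.

The divergence theorem on $W_+\cap\cO_\epsilon$ now gives $|Y_\epsilon|\ge\int_{\Omega_\epsilon}q+o(1)$. Subtracting this from \eqref{areaP} and using \eqref{BS}, we obtain $F(Y)\le4\pi\|G\|_{HS}^2$.
\end{proof}

\end{document}
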